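\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\KK}{\widetilde{K}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GW}{GW}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{On twists of affine space over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

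\begin{abstract}
A variety over a finite field $\F_q$ which becomes an affine space over $\F_{q^2}$ may carry vector bundles that are not stably trivial. For every $q$, every $n\geq 99$ and every $r\geq1$, we construct a twist $X$ of $\A^n$ over $\F_q$, split by $\F_{q^2}$, with $K_0(X)\cong\Z\oplus(\Z/2\Z)^r$. Hence a single affine space has infinitely many twists over each finite field, and they remain distinct after multiplication by any affine space. The main step is an explicit morphism between two affine threefolds with different Grothendieck groups, both of which are stably isomorphic to $\SL_2$ over $\F_{q^2}$. As an application, we get infinitely many conjugacy classes of involutions of $\A^{2n}$ over $\F_q$ which are all linearizable over $\F_{q^2}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field with separable closure $\overline{k}$. A twist, or separable form, of the affine space $\A^n$ over $k$ is a $k$-variety $X$ such that $X_{\overline{k}}\cong\A^n_{\overline{k}}$. For a finite Galois extension $L/k$, the twists with $X_L\cong\A^n_L$ are classified by the set $\operatorname{H}^1(\Gal(L/k),\Aut(\A^n_L))$. All twists are trivial for $n=1$, and also for $n=2$ by a theorem of Kambayashi \cite{Ka}. Whether this persists in higher dimension is a classical problem of affine algebraic geometry. It is listed as open, already for $n=3$, in \cite{DGL} and \cite[\S6]{Gu}, where positive results under extra hypotheses can be found. Two neighbouring problems are known to have negative answers. The affine line has non-trivial purely inseparable forms \cite{Ru}. Also, there are non-linearizable actions on affine space which become linearizable over a quadratic extension, by Freudenburg and Moser-Jauslin \cite{FM}, see also \cite{Wi}.

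Now suppose that $k=\F_q$ is finite. Here the usual ways of detecting a twist are not available. Torsors under connected algebraic groups are trivial by Lang's theorem \cite{La}, the Brauer group of $k$ is zero, and the trace formula shows that a twist of $\A^n$ has the same zeta function as $\A^n$. So even if one does not expect all twists to be trivial, two weaker questions remain. First, does $\A^n$ have only finitely many twists over $\F_q$? Second, is every twist $X$ stably trivial, that is, is $X\times\A^m$ an affine space for some $m$?

We answer both questions in the negative, over every finite field. For each $r\geq1$ we construct a polynomial over $\F_q$ in $100$ variables which is a coordinate over $\F_{q^2}$, and whose zero locus $X_r$ satisfies
$$K_0(X_r)\cong\Z\oplus(\Z/2\Z)^r,$$
see Theorem \ref{main}. In particular, the Quillen--Suslin theorem fails for twists of polynomial rings over $\F_q$. We know of no earlier answer to either question over a finite field. Our result also shows that the assertion of the preprint \cite{Sub}, that all separable forms of affine space are trivial, is not correct. We have not tried to optimize the dimension, and we prove nothing for $3\leq n\leq 98$.

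The idea is to find a morphism of smooth affine varieties $Y\rightarrow Y'$ which is, over $\F_{q^2}$ and up to stabilization, homotopic to an isomorphism, although $K_0(Y)\not\cong K_0(Y')$. Deformation to the normal cone of its graph gives a family over the affine line. After stabilization this family is trivial over $\F_{q^2}$, but over $\F_q$ the Grothendieck group of its fibres jumps at the origin. Any such family produces a twist of affine space.

We use the affine modifications and suspensions of Kaliman and Zaidenberg \cite{KZ}, and the fibre product trick of Danielewski \cite{Da}. Asok, Dubouloz and {\O}stv{\ae}r \cite{ADO} showed that deformation spaces are models for motivic suspensions, and Lemma \ref{susp}(i) below is a $K$-theoretic form of their result.

\subsection{Outline}
In Section 2 we attach a hypersurface to a family over $\A^1$. We compute its Grothendieck group in Lemma \ref{Kth}, and we prove in Proposition \ref{coord} that it is an affine space when the family is trivial. Section 3 deals with endomorphisms of the split affine quadric of dimension five. Using theorems of Morel, Asok--Hoyois--Wendt, Lindel and Vorst, we straighten the graph of any endomorphism which is bijective on $K_1$.

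Section 4 contains the explicit morphism of threefolds. It exists because $-1$ is a norm, see Lemma \ref{lift}. In Section 5 we prove Theorem \ref{main}, and we draw consequences for involutions and for other ground fields.

\subsection{Notation and conventions}
From now on, $k$ is a perfect field and $L/k$ is a quadratic extension, with non-trivial automorphism $\sigma:\lambda\mapsto\overline{\lambda}$ and norm $N$. We assume that
\begin{equation}\label{norm}
N(\varepsilon)=-1\quad\text{for some }\varepsilon\in L.
\end{equation}
This always holds if $k$ is finite. We put $k'=L$ if $k$ is finite, and $k'=\overline{k}$ otherwise. There is no restriction on the characteristic.

A polynomial is a coordinate if it is a component of an automorphism of the affine space. For a smooth scheme $X$ over a field $F$ and $i\in\{0,1\}$, we write
$$\KK_i(X)=\coker\big(K_i(F)\rightarrow K_i(X)\big).$$
We use freely localization, d\'evissage, Tor-independent base change, and the invariance of the $K$-theory of regular schemes under torsors for vector bundles, see \cite{Qu,TT}.

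The subgroup of $\GL_n(R)$ generated by the elementary matrices is $\operatorname{E}_n(R)$. For a unimodular pair $(a,b)$ in a ring $R$, the Mennicke symbol $[a,b]\in SK_1(R)$ is the class of any matrix of $\SL_2(R)$ with first column $(a,b)^T$. It satisfies $[a+cb,b]=[a,b]$ and $[a,bb']=[a,b]+[a,b']$, see \cite{BMS}.

\section{The hypersurface attached to a family}

In this section the ground field $F$ is arbitrary. Let $Z\subseteq\A^a$ be a closed subscheme whose ideal is generated by $f_1,\dots,f_c$, and let $\tau$ be a polynomial on $\A^a$. The generators may be redundant, or even zero. We study the hypersurface
$$X:\ \tau=u_1f_1+\dots+u_cf_c\qquad\text{in }\A^a\times\A^c.$$

\begin{lem}\label{Kth}
Assume that $Z$ is smooth and that $Z_0=Z\cap\{\tau=0\}$ is a smooth Cartier divisor on $Z$. Then $X$ is smooth and
$$\KK_0(X)\cong\coker\big(K_0(Z)\rightarrow K_0(Z_0)\big).$$
If $K_0(Z)\rightarrow K_0(Z_0)$ is injective, then also $\KK_1(X)\cong\coker(K_1(Z)\rightarrow K_1(Z_0))$. Both isomorphisms are induced by pull-back from $Z_0$ to $Z_0\times\A^c$, followed by push-forward to $X$.
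\end{lem}

\begin{proof}
Let $\pi:X\rightarrow\A^a$ be the projection, and let $U=\A^a\setminus Z$. Over $U$, the map $\pi$ is a torsor under the kernel of the surjection $(f_i):\mathcal{O}_U^c\rightarrow\mathcal{O}_U$. So $\pi^{-1}(U)$ is smooth and $K_*(U)\cong K_*(\pi^{-1}(U))$.

On the other hand, $\pi^{-1}(Z)=Z_0\times\A^c$ as schemes. At a point of this locus, the differential of the equation of $X$ is $d\tau-\sum u_i\,df_i$, which is non-zero on the tangent space of $Z$. Hence $X$ is smooth. Moreover, $X$ and $Z$ are Tor-independent over $\A^a$, because the equation of $X$ restricts to the non-zero-divisor $\tau$ on $Z\times\A^c$.

Thus $\pi^*$ maps the localization sequence of $Z\subseteq\A^a$ to that of $Z_0\times\A^c\subseteq X$, and it is bijective on the terms of the open parts. We get an exact sequence
\begin{multline*}
K_1(Z)\rightarrow K_1(\A^a)\oplus K_1(Z_0)\rightarrow K_1(X)\\
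\rightarrow K_0(Z)\rightarrow K_0(\A^a)\oplus K_0(Z_0)\rightarrow K_0(X)\rightarrow0.
\end{multline*}
The result follows after dividing by the images of $K_i(\A^a)=K_i(F)$.
\end{proof}

The next lemma is well known, compare \cite{SY}.

\begin{lem}\label{emb}
Let $i:Z\rightarrow\A^a$ and $j:Z\rightarrow\A^b$ be closed embeddings. Then some automorphism of $\A^a\times\A^b$ carries the embedding $(i,0)$ to the embedding $(0,j)$.
\end{lem}

\begin{proof}
Choose polynomial maps $I$ and $J$ with $I\circ j=i$ and $J\circ i=j$. Apply first $(p,q)\mapsto(p,q+J(p))$, and then $(p,q)\mapsto(p-I(q),q)$.
\end{proof}

\begin{prop}\label{coord}
Let $F'/F$ be a field extension. Suppose that there is an isomorphism $Z_{F'}\cong T\times\A^1$ under which $\tau$ is the second projection, where $T\subseteq\A^{b-1}_{F'}$ is a closed subscheme defined by $d$ equations. Consider
$$P=\tau-\sum_{i=1}^cu_if_i-\sum_{j=1}^bv_jw_j$$
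as a polynomial in $2a+2b+c+d$ variables, of which $a+d$ do not occur. Then $P$ is a coordinate over $F'$.
\end{prop}

\begin{proof}
Let $R$ be the coordinate ring over $F'$ of $\A^a\times\A^b$, where the $w_j$ are the coordinates of the second factor. The ideal $J\subseteq R$ of $Z\times0$ is generated by the row $\mathbf{f}=(f_1,\dots,f_c,w_1,\dots,w_b)$. We apply Lemma \ref{emb} to the given embedding of $Z$ and to $Z_{F'}\cong T\times\A^1\subseteq\A^b$. It shows that $R=R_0[t]$ for a polynomial ring $R_0$, in such a way that $\tau\equiv t \bmod J$ and $J$ is generated by a row $\mathbf{g}$ of $a+d$ elements $g_l\in R_0$.

Since $\mathbf{f}$ and $\mathbf{g}$ generate the same ideal, elementary operations transform $(\mathbf{f},0)$ into $(\mathbf{f},\mathbf{g})$, and then into $(0,\mathbf{g})$. So an invertible $R$-linear change of the $u_i$, the $v_j$ and the $a+d$ unused variables gives $P=\tau-\sum u'_lg_l$. Write $\tau=t+\sum r_lg_l$ with $r_l\in R$, and put $u''_l=u'_l-r_l$. Then $P=t-\sum u''_lg_l$. This is a coordinate, because the $g_l$ do not involve $t$.
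\end{proof}

\subsection{Deformation spaces and suspensions}

\begin{defn}
Let $M$ be an affine variety, and let $Y\subseteq M$ be a closed subscheme with ideal $I$. The deformation space of the pair is
$$D(M,Y)=\Spec F[M][\tau,I/\tau].$$
The suspension of a hypersurface $Y:H=0$ in $\A^a$ is the hypersurface $\Sigma Y:H=xy$ in $\A^{a+2}$. Thus $\Sigma Y=D(\A^a,Y)$, with $x=\tau$.
\end{defn}

The open set $\tau\neq0$ of $D(M,Y)$ is $M\times\Gm$. If $M$ and $Y$ are smooth, then $\tau:D(M,Y)\rightarrow\A^1$ is smooth, and its fibre at $0$ is the normal bundle of $Y$ in $M$, see \cite[Chapter 5]{Fu}. The construction commutes with extensions of $F$. Directly from the definition, we have isomorphisms compatible with $\tau$:
\begin{equation}\label{stab}
D(M\times\A^1,Y\times\A^1)\cong D(M,Y)\times\A^1\cong D(M\times\A^1,Y\times0).
\end{equation}

Let $\varphi:Y\rightarrow Y'$ be a morphism between hypersurfaces $H=0$ and $H'=0$. Extend it to a polynomial map $\Phi$ of the ambient spaces, and write $H'\circ\Phi=\alpha H$. We define
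$$\Sigma\varphi:\Sigma Y\rightarrow\Sigma Y',\qquad(p,x,y)\mapsto(\Phi(p),x,\alpha(p)y).$$
The choice of $\Phi$ will not matter.

\begin{lem}\label{susp}
Let $Y$ and $Y'$ be non-empty smooth hypersurfaces.
\begin{enumerate}
\item[(i)] The variety $\Sigma Y$ is smooth, and $\KK_i(\Sigma Y)\cong\KK_i(Y)$ for $i=0,1$. For any $\varphi:Y\rightarrow Y'$, these isomorphisms identify $(\Sigma\varphi)^*$ with $\varphi^*$.
\item[(ii)] If $Y,Y'\subseteq\A^4$ and $Y\times\A^1\cong Y'\times\A^1$, then $\Sigma Y\times\A^6\cong\Sigma Y'\times\A^6$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), apply Lemma \ref{Kth} to the hyperplane $x=0$ of $\A^{a+1}$ and to the polynomial $H$. The isomorphisms are given by push-forward from the Cartier divisor $x=0$ of $\Sigma Y$, which is $Y\times\A^1$. Since $\Sigma\varphi$ preserves the function $x$, the compatibility follows from base change.

For (ii), the pairs $(\A^{10},Y\times\A^1\times0)$ and $(\A^{10},Y'\times\A^1\times0)$ are isomorphic by Lemma \ref{emb}. By (\ref{stab}), their deformation spaces are $\Sigma Y\times\A^6$ and $\Sigma Y'\times\A^6$.
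\end{proof}

\section{On endomorphisms of the five-dimensional quadric}

In this section we work over $k'$, and we consider the quadric
$$Q:\ x\cdot y=x_1y_1+x_2y_2+x_3y_3=1\qquad\text{in }\A^6.$$
If we view $\Gm$ as the curve $x_1y_1-1=0$, then $\Sigma\Gm=\SL_2$ and $\Sigma\SL_2=Q$, up to signs of the variables. By Lemma \ref{susp},
$$\KK_1(Q)\cong\KK_1(\SL_2)\cong\KK_1(\Gm)=\Z,$$
where the last group is generated by the unit $x_1$. The group $\KK_1(\SL_2)$ is generated by the class of the tautological matrix, see \cite[\S2]{Su}.

Two endomorphisms of $Q$ are called homotopic if they are joined by a chain of morphisms $Q\times\A^1\rightarrow Q$. By \cite[\S4.2]{AHW}, the homotopy classes are exactly the endomorphisms of $Q$ in the $\A^1$-homotopy category. There $Q\simeq\A^3\setminus0\simeq S^2\wedge\Gm^{\wedge3}$ is simply connected, and its endomorphisms are computed in \cite[Corollary 6.43]{Mo}. (The presentation lemma needed in \cite{Mo} is proved over finite fields in \cite{HK}.) This gives the following statement, where $\GW$ is the Grothendieck--Witt ring.

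\begin{thm}[Morel, Asok--Hoyois--Wendt]\label{degree}
Over a perfect field $F$, there is a bijection $\deg$ from the set of homotopy classes of endomorphisms of $Q$ to $\GW(F)$. It sends composition to the product, and the sum defined by the suspension structure to the sum. For $c\in F^*$, the automorphism $(x_1,y_1)\mapsto(cx_1,c^{-1}y_1)$ has degree $\langle c\rangle$.
\end{thm}

We also need two results on polynomial extensions, from \cite{Li} and \cite{Vo}.

\begin{thm}[Lindel, Vorst]\label{LV}
Let $R$ be a smooth algebra over a field. Then every finitely generated projective $R[t]$-module is extended from $R$, and $\GL_n(R[t])=\operatorname{E}_n(R[t])\GL_n(R)$ for $n\geq3$.
\end{thm}

\begin{lem}\label{unit}
Let $\psi$ be an endomorphism of $Q$ over $k'$ which is bijective on $\KK_1(Q)$. Then $\gamma\circ\psi$ is homotopic to the identity for some automorphism $\gamma$ of $Q$.
\end{lem}

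\begin{proof}
The functor $K_1$ is representable by a loop space in the $\A^1$-homotopy category \cite{MV}. Hence the action on $\KK_1(Q)$ defines an additive map $\GW(k')\rightarrow\Z$. The automorphism in Theorem \ref{degree} is the double suspension of multiplication by $c$ on $\Gm$, so it acts trivially on $\KK_1(Q)$. As the classes $\langle c\rangle$ generate $\GW(k')$, our map is the rank. Therefore $\deg\psi$ has rank $\pm1$.

The exchange of $x_1$ and $y_1$ is the double suspension of the inversion of $\Gm$, so its degree has rank $-1$. We may thus assume that $\deg\psi$ has rank $1$. The field $k'$ is finite or algebraically closed, so an element of $\GW(k')$ is determined by its rank and its discriminant. Hence $\deg\psi=\langle c\rangle$ for some $c$. Composing with an automorphism of degree $\langle c^{-1}\rangle$, we get degree $1$.
\end{proof}

\begin{prop}\label{graph}
Let $\psi$ be an endomorphism of $Q$ which is homotopic to the identity. Then there is an automorphism $\Theta$ of $Q\times\A^6$ such that $\Theta(q,q)=(\psi(q),q)$ for all $q\in Q$.
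\end{prop}

\begin{proof}
Let $R=k'[Q]$. The first three components of a morphism $Q\times\A^1\rightarrow Q$ form a unimodular column $\xi(t)$ over $R[t]$. By Theorem \ref{LV}, a complement of $R[t]\xi(t)$ in $R[t]^3$ is extended from $R$. So $\xi(t)=E(t)\xi(0)$ for some $E(t)\in\GL_3(R[t])$. Replacing $E(t)$ by $E(t)E(0)^{-1}$, we may assume that $E(0)=1$, and then $E(t)\in\operatorname{E}_3(R[t])$ by Theorem \ref{LV} again. Going along a chain of homotopies, we find $E\in\operatorname{E}_3(R)$ with $\psi^*x=Ex$.

The column $y'=E^T\psi^*y$ satisfies $x\cdot y'=1$. Hence the alternating matrix $A=y'y^T-yy'^T$ satisfies $Ax=y'-y$. Lift $E$ to a product of elementary matrices over $k'[\A^6]$, and lift $A$ to an alternating matrix over the same ring. Then
$$\Theta\big((x,y),p\big)=\Big(\big(E(p)x,\ (E(p)^T)^{-1}(y+A(p)x)\big),\ p\Big)$$
is the required automorphism.
\end{proof}

\section{An explicit morphism between two affine threefolds}

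In this section we construct threefolds $S$ and $S'$ over $k$ with different Grothendieck groups, and a $k$-morphism $S\rightarrow S'$ which is bijective on $\KK_1$ over $k'$.

We fix a $k$-basis of $L$. It identifies $L$ with the affine plane, and $\operatorname{End}_k(L)=L\oplus L\sigma$ with $M_2(k)$. For a $k$-algebra $R$ and $\lambda,\mu\in L\otimes_kR$, we have
$$\tr(\lambda+\mu\sigma)=\lambda+\overline{\lambda},\qquad\det(\lambda+\mu\sigma)=N(\lambda)-N(\mu).$$
Let $z\in L\otimes_kk[\A^2]\subseteq M_2(k[\A^2])$ be the tautological element. Put $h=N(z)-1$, and let $C\subseteq\A^2$ be the circle $h=0$.

\subsection{Extending the rotation matrix to the plane}

\begin{lem}\label{lift}
There is a matrix $G\in\SL_2(k[\A^2])$ such that $G\equiv z\bmod h$.
\end{lem}

\begin{proof}
Let $R=k[C]$. Since $z\overline{z}=1$ in $R$, the formula $\rho(\lambda+\mu\sigma)=\lambda+z\mu\sigma$ defines an $R$-algebra automorphism of $M_2(R)$, which preserves trace and determinant. By (\ref{norm}), the matrix $\kappa=\varepsilon\sigma$ lies in $\SL_2(k)$, and
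$$z=\rho(\kappa)\kappa^{-1}.$$
Now $\kappa$ is a product of elementary matrices $1+n_0$, with $n_0\in M_2(k)$ nilpotent and non-zero. So it suffices to lift $1+n$ to $\SL_2(k[\A^2])$, where $n=\rho(n_0)$. Write
$$n=\begin{pmatrix}\alpha&\beta\\ \gamma&-\alpha\end{pmatrix},\qquad\alpha^2+\beta\gamma=0.$$
This matrix vanishes at no point of $C$, hence $\beta'\beta+\gamma'\gamma=1$ for some $\beta',\gamma'\in R$. As $n^2=0$, we have $1+n=(1+\beta'\beta n)(1+\gamma'\gamma n)$, that is,
$$1+n=\left(1+\beta'\begin{pmatrix}\alpha\beta&\beta^2\\-\alpha^2&-\alpha\beta\end{pmatrix}\right)
\left(1+\gamma'\begin{pmatrix}\alpha\gamma&-\alpha^2\\ \gamma^2&-\alpha\gamma\end{pmatrix}\right).$$
Both factors have determinant $1$ identically in $\alpha,\beta,\gamma,\beta',\gamma'$. So any lifts of these five elements to $k[\A^2]$ give a lift of $1+n$.
\end{proof}

\begin{rem}
The hypothesis (\ref{norm}) cannot be dropped from Lemma \ref{lift}. For $\mathbb{C}/\mathbb{R}$, the rotation matrix defines a non-trivial loop in $\SL_2(\mathbb{R})$, so it does not even extend continuously to the plane.
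\end{rem}

\subsection{The two threefolds}
Fix $\theta\in L\setminus k$, and let $m,\overline{m}\in M_2(k)$ be the matrices of multiplication by $\theta$ and $\overline{\theta}$. We denote by $\mathfrak{sl}_2\cong\A^3$ the space of matrices of trace zero. Consider the following hypersurfaces of $\A^4$:
\begin{align*}
S&=\{(z,w,u)\in\A^2\times\A^1\times\A^1:\ h=wu\}=\Sigma C,\\
S'&=\{(w,\eta)\in\A^1\times\mathfrak{sl}_2:\ \tr(\overline{m}\eta)+w\det\eta=1\}.
\end{align*}
We have $\det(m+w\eta)=N(\theta)+w\tr(\overline{m}\eta)+w^2\det\eta$. Hence, where $w\neq0$, the equation of $S'$ is equivalent to
\begin{equation}\label{det}
\det(m+w\eta)=N(\theta)+w.
\end{equation}

Over $L$, we use a basis in which $m=\diag(\theta,\overline{\theta})$, and we write
$$z=\begin{pmatrix}z_1&0\\0&z_2\end{pmatrix},\qquad\eta=\begin{pmatrix}s&b\\a&-s\end{pmatrix},\qquad\delta=\overline{\theta}-\theta\neq0.$$
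The equations become
$$S_L:\ z_1z_2-wu=1,\qquad S'_L:\ \delta s-w(s^2+ab)=1.$$
Both are geometrically integral, and $S_L=\SL_2$.

\begin{prop}\label{cyl}
There is an isomorphism $S'_L\times\A^1\cong\SL_2\times\A^1$. In particular, $S'$ is smooth.
\end{prop}

\begin{proof}
Consider the integral threefold $M:\ \delta s-ws^2-ac=1$ over $L$. Setting $c=wb$, we get $L[S']=L[M][c/w]$. The ring $R=L[M][t]$ has the two automorphisms
$$\big(s\mapsto s+at,\ \ c\mapsto c+t(\delta-2ws-wat)\big)\qquad\text{and}\qquad\big(t\mapsto t+c/\delta\big),$$
where the variables that are not listed are fixed. The first one sends the ideal $(w,c)$ to $(w,c+\delta t)$, and the second one sends $(w,t)$ to the same ideal. Since both fix $w$, we obtain
$$L[S'][t]=R[c/w]\cong R[(c+\delta t)/w]\cong R[t/w]=L[M][t/w].$$
Thus $S'_L\times\A^1\cong M\times\A^1$.

Next, the map $(s,a):M\rightarrow\A^2\setminus0$ is a $\Ga$-torsor for the action $(w,c)\mapsto(w+\lambda a,c-\lambda s^2)$. The first column makes $\SL_2$ a $\Ga$-torsor over the same base. As in \cite{Da}, the fibre product is a $\Ga$-torsor over each of the affine varieties $M$ and $\SL_2$, and such torsors are trivial. Hence $M\times\A^1\cong\SL_2\times\A^1$.
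\end{proof}

\begin{prop}\label{K0}
Let $F/k$ be a field extension into which $L$ does not embed. Then $\KK_0(S_F)\cong\Z/2\Z$ and $\KK_0(S'_F)=0$.
\end{prop}

\begin{proof}
The curve $C_F$ is the complement of a closed point of degree $2$ in a smooth conic with the rational point $z=1$. So $\KK_0(C_F)=\operatorname{Pic}(C_F)\cong\Z/2\Z$, and Lemma \ref{susp} gives the first claim.

The divisor $w=0$ of $S'_F$ is an affine plane, and it is principal. So its Grothendieck group has zero image in $K_0(S'_F)$. By (\ref{det}), the map $(w,\eta)\mapsto m+w\eta$ identifies its complement with the open set $\det\neq N(\theta)$ of $m+\mathfrak{sl}_2\cong\A^3$, whose Grothendieck group is $\Z$. We conclude by localization.
\end{proof}

\subsection{The morphism}
The matrix $\overline{m}$ has no eigenvector over $k$, so it is not triangular in our $k$-basis. Hence there is a strictly upper triangular $e\in M_2(k)$ with $\tr(\overline{m}e)=1$. It satisfies $\det(m+we)=N(\theta)+w$.

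Let $G$ be as in Lemma \ref{lift}. Since $z$ commutes with $m$, we can write $GmG^{-1}=m+h\Psi$, where $\Psi$ is a matrix of trace zero over $k[\A^2]$.

\begin{prop}\label{phi}
The formula
$$\varphi(z,w,u)=(w,\ u\Psi+GeG^{-1})$$
defines a $k$-morphism $\varphi:S\rightarrow S'$, and $\varphi^*:\KK_1(S'_{k'})\rightarrow\KK_1(S_{k'})$ is an isomorphism.
\end{prop}

\begin{proof}
On $S$, the matrix $\eta=u\Psi+GeG^{-1}$ has trace zero and satisfies
\begin{equation}\label{conj}
m+w\eta=G(m+we)G^{-1}.
\end{equation}
So (\ref{det}) holds. As $w$ is not a zero-divisor on $S$, the map $\varphi$ takes values in $S'$.

Now we work over $k'$, in the basis which diagonalizes $m$. Since $G\equiv z\bmod h$, the first column of $G^{-1}$ is $(p,hg)^T$, where $p,g\in k'[z_1,z_2]$ and $p\equiv z_2\bmod h$. The matrix $B=m+we-\theta\cdot1$ has determinant $w$, and its first column is divisible by $w$. Hence $B=B'\diag(w,1)$ with $B'\in\SL_2(k'[w])$. Subtract $\theta\cdot1$ from both sides of (\ref{conj}), and compare the first columns. Using $h=wu$ and dividing by $w$, we get
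$$\varphi^*\begin{pmatrix}s\\a\end{pmatrix}=GB'\begin{pmatrix}p\\ug\end{pmatrix}.$$

The pair $(s,a)$ is unimodular on $S'_{k'}$, by its equation. The matrix $GB'$ and the unimodular pair $(p,g)$ come from the polynomial ring $k'[z_1,z_2,w]$, whose $SK_1$ is zero. Moreover, $p\equiv z_2\bmod u$ on $S_{k'}$. Therefore
$$\varphi^*[s,a]=[p,ug]=[p,u]+[p,g]=[z_2,u].$$
This is the class of the tautological matrix $\left(\begin{smallmatrix}z_2&w\\u&z_1\end{smallmatrix}\right)$, which generates $\KK_1(S_{k'})\cong\Z$. So $\varphi^*$ is surjective. Its source is also isomorphic to $\Z$ by Proposition \ref{cyl}, hence it is bijective.
\end{proof}

\section{Twists of affine space with non-trivial vector bundles}

In this section we combine the previous constructions to prove our main result.

\begin{thm}\label{main}
Let $k=\F_q$ and $k'=\F_{q^2}$. More generally, let $k$ and $k'$ be as in \S1.2. For every $r\geq1$ there is a polynomial $P_r\in k[x_1,\dots,x_{100}]$ which is a coordinate over $k'$, and such that the hypersurface $X_r:P_r=0$ satisfies
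$$K_0(X_r)\cong\Z\oplus(\Z/2\Z)^r.$$
In particular, for every $n\geq99$, the varieties $X_r\times\A^{n-99}$ are pairwise non-isomorphic twists of $\A^n$ over $k$, split by $k'$, and none of them is stably trivial.
\end{thm}

\subsection{A geometrically trivial family whose Grothendieck group jumps}
Put $Y=\Sigma S$ and $Y'=\Sigma S'$, which are smooth hypersurfaces of $\A^6$, and put $\psi=\Sigma\varphi$. We consider the graph of $\psi$ and its deformation space:
$$\Gamma=\{(\psi(y),y):y\in Y\}\subseteq Y'\times\A^6,\qquad D=D(Y'\times\A^6,\Gamma).$$
The morphism $\tau:D\rightarrow\A^1$ is smooth. We denote its fibre at $0$ by $D_0$.

\begin{prop}\label{family}
The family $D$ has the following properties.
\begin{enumerate}
\item[(i)] Over $k'$, there is an isomorphism $D\times\A^6\cong Q\times\A^{12}\times\A^1$ under which $\tau$ is the last projection.
\item[(ii)] If $F/k$ is a field extension into which $L$ does not embed, then the cokernel of $K_0(D_F)\rightarrow K_0(D_{0,F})$ is $\Z/2\Z$.
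\item[(iii)] There is a closed embedding $D\subseteq\A^{14}$ over $k$ whose ideal is generated by $15$ elements.
\end{enumerate}
\end{prop}

\begin{proof}
(i) We work over $k'$. A linear change of coordinates of $\A^6$ identifies $Y$ with $Q$. By Proposition \ref{cyl} and Lemma \ref{susp}(ii), there is an isomorphism $\beta:Y'\times\A^6\rightarrow Q\times\A^6$. Write
$$\beta(\psi(q),0)=(\psi_1(q),\psi_2(q)).$$
By Proposition \ref{phi} and Lemma \ref{susp}(i), the endomorphism $\psi_1$ of $Q$ is bijective on $\KK_1(Q)$. After composing $\beta$ with an automorphism of $Q$, we may assume by Lemma \ref{unit} that $\psi_1$ is homotopic to the identity.

By (\ref{stab}), $D\times\A^6$ is the deformation space of $\Gamma\times0$ in $Y'\times\A^6\times\A^6$. Applying $\beta$ to the first and third factors, we identify this pair with
$$\{(\psi_1(q),q,\psi_2(q)):q\in Q\}\subseteq Q\times\A^6\times\A^6.$$
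The inverse of the automorphism $\Theta$ of Proposition \ref{graph} moves this subvariety to $\{(q,q,\psi_2(q))\}$. This is the graph of a morphism $Q\rightarrow\A^{12}$, so a translation moves it to $Q\times0$. Finally, $D(Q,Q)=Q\times\A^1$, and (\ref{stab}) gives $D(Q\times\A^{12},Q\times0)\cong Q\times\A^{12}\times\A^1$.

(ii) We work over $F$. By Proposition \ref{K0} and Lemma \ref{susp}(i), we have $\KK_0(Y)\cong\Z/2\Z$ and $\KK_0(Y')=0$. The complement of $D_0$ is $Y'\times\A^6\times\Gm$, so its Grothendieck group is $\Z$. Hence $K_0(D)$ is generated by $[\mathcal{O}_D]$ and by classes pushed forward from $D_0$. The latter restrict to zero on $D_0$, because the normal bundle of $D_0$ is trivial. So the cokernel is $\KK_0(D_0)$. This equals $\KK_0(Y)$, since $D_0$ is a vector bundle over $\Gamma\cong Y$.

(iii) Let $H$ be the equation of $Y$, and let $\Phi:\A^6\rightarrow\A^6$ extend $\psi$. In the coordinates $(y',y)$ of $Y'\times\A^6$, the ideal of $\Gamma$ is generated by $H(y)$ and the six components of $y'-\Phi(y)$. So $k[D]$ is generated by $\tau$, the six components of $y$, and the quotients of these seven elements by $\tau$. This gives $D\subseteq\A^{14}$.

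By Forster's theorem \cite{Fo}, a finitely generated module over a noetherian ring $R$ is generated by $\max_{\mathfrak p}(\mu_{\mathfrak p}+\dim R/\mathfrak p)$ elements, where $\mu_{\mathfrak p}$ is its minimal number of generators at the prime $\mathfrak p$. For the ideal of a smooth subvariety of $\A^{14}$, this number is at most $15$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r$ distinct closed points of odd degree on $\A^1_k$, and let $V$ be their union. This is possible over every field, since a finite field has irreducible polynomials of all degrees. The residue fields $F_1,\dots,F_r$ are separable over $k$, and $L$ embeds in none of them. Consider the smooth scheme
$$Z=D\times\A^6\times V\subseteq\A^{21},$$
which is defined by $16$ equations. By Proposition \ref{family}(i), we have $Z_{k'}\cong T\times\A^1$, with $\tau$ as the second projection. Here $T=Q\times\A^{12}\times V_{k'}\subseteq\A^{19}$ is defined by two equations.

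We apply Proposition \ref{coord} with $(a,b,c,d)=(21,20,16,2)$. It gives a polynomial $P_r$ over $k$, in $42+40+16+2=100$ variables, which is a coordinate over $k'$. Hence $X_{r,k'}\cong\A^{99}_{k'}$.

On the other hand, $X_r$ is the hypersurface of Lemma \ref{Kth} for the subscheme $Z\times0\subseteq\A^{41}$ and the generators $f_1,\dots,f_{16},w_1,\dots,w_{20},0,\dots,0$ of its ideal. So Proposition \ref{family}(ii) gives
$$\KK_0(X_r)\cong\bigoplus_{i=1}^r\coker\big(K_0(D_{F_i})\rightarrow K_0(D_{0,F_i})\big)\cong(\Z/2\Z)^r,$$
and the rank splits off the summand $\Z$ of $K_0(X_r)$. The last assertion follows from $K_0(X_r\times\A^m)=K_0(X_r)$ and $K_0(\A^m)=\Z$.
\end{proof}

\begin{rem}
Let $X$ be any twist of an affine space which is split by a quadratic extension. Restriction followed by transfer is multiplication by $2$, so $\KK_0(X)$ is killed by $2$. Hence, for $n\geq99$, the finite groups which occur as $\KK_0(X)$ for a twist of $\A^n$ over $\F_q$ split by $\F_{q^2}$ are exactly the elementary abelian $2$-groups.
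\end{rem}

\subsection{Some consequences}

\begin{cor}
For every $q$ and every $n\geq99$, the set
$$\operatorname{H}^1\big(\Gal(\F_{q^2}/\F_q),\Aut(\A^n_{\F_{q^2}})\big)$$
is infinite. Infinitely many of the corresponding twists carry vector bundles that are not stably trivial, and these twists are not $\A^1$-contractible.
\end{cor}

\begin{proof}
This follows from Theorem \ref{main}, since a smooth $\A^1$-contractible variety has Grothendieck group $\Z$ by \cite{MV}.
\end{proof}

\begin{cor}
For every $q$ and every $n\geq99$, the group $\Aut(\A^{2n}_{\F_q})$ contains infinitely many conjugacy classes of non-linearizable involutions which become conjugate over $\F_{q^2}$ to the exchange of the two factors of $\A^n\times\A^n$.
\end{cor}

\begin{proof}
Let $k=\F_q$, $L=\F_{q^2}$ and $X=X_r\times\A^{n-99}$. The Weil restriction of $X_L\cong\A^n_L$ to $k$ is isomorphic to $\A^{2n}_k$. Its points over a $k$-algebra $R$ are $X(R\otimes_kL)$, so $\sigma$ induces an involution of it with fixed scheme $X$. Over $L$, this involution is the exchange of the factors of $X_L\times X_L$. Conjugate involutions have isomorphic fixed schemes, and the fixed scheme of a linear involution is an affine space. We conclude by Theorem \ref{main}.
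\end{proof}

\begin{cor}
Let $F$ be a finitely generated field or a non-archimedean local field, and let $n\geq99$. Then $\A^n$ has infinitely many twists over $F$ which are pairwise not stably isomorphic.
\end{cor}

\begin{proof}
Suppose first that $F$ has characteristic zero. There is some $c\in F$ such that $1+c^2$ is not a square. For finitely generated fields this follows from Hilbert's irreducibility theorem. A $p$-adic field has non-squares, and all its elements are sums of squares, so its squares are not closed under addition. In $F(\sqrt{1+c^2})$, the element $c+\sqrt{1+c^2}$ has norm $-1$. Thus Theorem \ref{main} applies with $k=F$.

In characteristic $p$, let $k$ be the algebraic closure of $\F_p$ in $F$. It is a finite field, and its quadratic extension $L$ does not embed in $F$. In the proof of Theorem \ref{main}, the extensions $F_i/k$ are Galois of odd degree. So $V_F$ consists of $r'\geq r$ points of odd degree over $F$, and $L$ embeds in none of their residue fields. The same computation gives $\KK_0(X_{r,F})\cong(\Z/2\Z)^{r'}$, and these finite groups have unbounded order.
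\end{proof}

\end{document}
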